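# One spare equation suffices: identifiability of Gaussian mixtures and of tensors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Améndola, Faugère and Sturmfels that a general mixture of $k$ univariate Gaussians is determined by its first $3k$ moments. We also prove the conjecture of Améndola, Ranestad and Sturmfels that bivariate Gaussian moment varieties are never defective. For moments of order $d\ge8$ in $n$ variables, with finitely many exceptional pairs $(n,d)$, we show that a general mixture is identifiable whenever there are more moments than parameters. The same method gives the exact generic rank, and identifiability in every subgeneric rank, for almost all tensor formats of order at least four.

## 1. Introduction

We work over $\mathbb C$. Let $X$ be an irreducible closed cone of dimension $m\ge2$ that spans a vector space $W$ of dimension $N$. Let $\sigma_k$ be the closure of the set of sums of $k$ points of $X$. Call $X$

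- *$k$-nondefective* if $\dim\sigma_k=\min(km,N)$;
- *$k$-identifiable* if a general point of $\sigma_k$ is a sum of $k$ points of $X$ in exactly one way, up to order.

Identifiability is impossible when $km>N$. One expects it when $km<N$, and the largest such $k$ is the hardest case.

### Gaussian mixtures

Here $X$ is the cone over the moments of order at most $d$ of $n$-dimensional Gaussians. For $d\ge2$ we have $m=\binom{n+2}2$ and $N=\binom{n+d}n$. Identifiability, called *rational identifiability* in statistics, implies that almost every real mixture is determined by these moments.

The problem goes back to Pearson [Pe]. For $n=1$, Améndola, Faugère and Sturmfels conjectured that $d=3k$ suffices [AFS, Conjecture 15]. Lazard [La] had proved the case $k=2$. Améndola, Ranestad and Sturmfels proved nondefectivity for $n=1$ and conjectured it for $n=2$ [ARS, Conjecture 2]. The best known general bound for rational identifiability was $3k+2$, due to Lindberg, Améndola and Rodriguez [LAR]. Henriksson, Ranestad, Seccia and Yu [HRSY] obtained the same bound for gamma and inverse Gaussian mixtures.

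For $n\ge2$ and $d\ge5$, Blomenhofer and Casarotti [BC] proved nondefectivity for $k\le\binom{n+d-1}d/(m-1)-(m-1)$. The usual route from such results to identifiability is the theorem of Massarenti and Mella [MM]. It requires $(k+1)m\le N$.

**Theorem 1.** A general mixture of $k$ univariate Gaussians is rationally identifiable from its moments of order at most $3k$. For $k\ge2$ this is optimal: general moments of order at most $3k-1$ are shared by at least $1\cdot4\cdot7\cdots(3k-2)$ complex mixtures.

The bound $3k$ also holds for gamma, inverse Gaussian and log-normal mixtures.

**Theorem 2.** Let $X$ be the Gaussian moment cone.

(a) If $n=2$, then $X$ is $k$-nondefective for all $d$ and $k$.

(b) If $n\ge2$ and $\binom{n+d-2}{d-1}\ge3m^3$, then $X$ is $k$-nondefective for all $k$, and $k$-identifiable whenever $km<N$.

The hypothesis of (b) holds for all but finitely many pairs with $n\ge2$ and $d\ge8$. For example, it holds for $n=10$ and $d\ge16$.

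### Tensors

Now let $X$ be the cone of rank-one tensors in $\mathbb C^{n_1}\otimes\dots\otimes\mathbb C^{n_t}$, where $2\le n_1\le\dots\le n_t$. Then $N=\prod n_j$ and $m=1+\sum(n_j-1)$. Outside explicit lists of exceptions, $X$ is conjectured to be nondefective [AOP], and identifiable for $km<N$ [BCO, COV].

The dimensions of all $\sigma_k$ are known for $n\times n\times n$ tensors [Li] and for binary tensors [CGG]. For $n\times\dots\times n$ tensors, [AOP] leaves a window of up to $n$ values of $k$. For arbitrary formats, [BC] leaves the window $|k-N/m|<m$. Identifiability then follows from [MM] when $X$ is $(k+1)$-nondefective and $(k+1)m\le N$. It has also been checked by computer for $N\le15000$ [COV].

**Theorem 3.** Suppose $n_1^2N\ge2000\,m^5$. Then $X$ is $k$-nondefective for all $k$, so the generic rank is $\lceil N/m\rceil$. Moreover, $X$ is $k$-identifiable whenever $km<N$.

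This covers all but finitely many formats $n\times\dots\times n$ of order $t\ge4$. For each fixed $t\ge4$, the proportion of formats with sides at most $n$ that it covers tends to $1$ as $n\to\infty$.

Theorem 3 does not settle the two tensor conjectures in full. In particular, it says nothing about order three. Theorems 2(b) and 3 do not decide identifiability when $km=N$.

### Method

The starting point is Pogudin's proof of the primitive element theorem for fields with operators [Po]. He takes an algebraic relation satisfied by a candidate generator and differentiates it with respect to free parameters. This gives a linear relation involving truncated exponentials. Differential operators with constant coefficients then recover the hidden generators from it.

Gaussian moments are truncated exponentials. Theorem 1 says that the moment of order $3k$ is a primitive element, over the lower moments, for the field of symmetric functions of the components. Sections 2 and 3 prove it by Pogudin's strategy. Section 4 gives a new way to construct the required linear relation in higher dimension, and Sections 5 and 6 apply it.

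## 2. Differentiating the relation

Write $T_x\subset W$ for the tangent space at a smooth point $x\in X$. By Terracini's lemma, $\dim\sigma_k$ is the largest dimension of a sum $T_{x_1}+\dots+T_{x_k}$. We also use two classical facts about an irreducible nondegenerate complex projective variety of positive dimension.

- A general hyperplane section spans its hyperplane.
- (*Trisecant lemma*, see [CC].) If the codimension is at least $k$, the span of $k$ general points contains no other point of the variety.

If $H\in W^*$ vanishes on $T_x$, then $x$ is a critical point of $H|_X$. Its Hessian $\operatorname{Hess}_{H,x}$ is a symmetric form on $T_x$, whose radical $K_{H,x}$ contains $x$.

A **$(k,\rho)$-witness** consists of smooth points $x_1,\dots,x_k$ with independent tangent spaces, and a functional $H$ vanishing on those spaces, such that $\operatorname{rank}\operatorname{Hess}_{H,x_1}\ge\rho$. Deleting points other than $x_1$ gives witnesses for smaller $k$.

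The following is a form of the weak defectivity criterion of Chiantini and Ciliberto [CC].

**Proposition 4.** Suppose a $(k,\rho)$-witness exists. Let $y\in\sigma_k$ be general, with decompositions $y=\sum x_i=\sum x_i'$. Then both tuples are general in $X^k$. There is an $H$ whose Hessians at all these points have rank at least $\rho$, and
$$\bigoplus_iK_{H,x_i}=\bigoplus_iK_{H,x_i'}.$$

*Proof.* Over the tuples with independent tangent spaces, the annihilators of those spaces form a vector bundle. Its total space is irreducible and stable under permutations of the points. The rank condition is open, so a general member of the bundle satisfies it at all $k$ points.

Since $\dim\sigma_k=km$, no proper closed subset of $X^k$ dominates $\sigma_k$. Hence all decompositions of a general $y$ lie in any prescribed dense open set. In particular,
$$T_y\sigma_k=\bigoplus T_{x_i}=\bigoplus T_{x_i'},$$
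and a general $H$ vanishing on this space satisfies the rank condition for both tuples.

Choose a polynomial $R$ vanishing on $\sigma_k$ with $dR_y=H$. Differentiating the relation $R(x_1+\dots+x_k)=0$ twice gives
$$d^2R_y\Big(\sum u_i,\sum v_i\Big)=-\sum_i\operatorname{Hess}_{H,x_i}(u_i,v_i)\qquad(u_i,v_i\in T_{x_i}).$$
So $\bigoplus K_{H,x_i}$ is the radical of $d^2R_y$ on $T_y\sigma_k$. This radical does not depend on the decomposition. ∎

**Corollary 5.** If a $(k,m-1)$-witness exists, then $X$ is $k$-identifiable.

*Proof.* Here $K_{H,x_i}=\mathbb Cx_i$, so the two decompositions have the same span. Since $H\ne0$, we have $km<N$, and therefore $k\le N-m$. By the trisecant lemma the summands agree up to order and scalars. Linear independence fixes the scalars. ∎

## 3. Proof of Theorem 1

Let $S_i$ be the space of forms of degree $i$ in $\xi_1,\dots,\xi_n$. Let $A_d=S_0\oplus\dots\oplus S_d$ be the algebra of truncated power series, and put $P=S_0\oplus S_1\oplus S_2$.

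Moment generating functions identify the Gaussian cone with the closure of
$$\{we^Q:\ w\in\mathbb C,\ Q=\ell+q,\ \ell\in S_1,\ q\in S_2\}\subset A_d.$$
Where $w\ne0$, this is a graph over an open subset of $A_2$. So it is smooth there, even when $q=0$. At $e^Q$ we have
$$T_{e^Q}=Pe^Q,\qquad\operatorname{Hess}_{H,e^Q}(re^Q,se^Q)=H(rse^Q).$$

**Sufficiency.** Let $n=1$ and $d=3k$. Take the points $e^{\mu_i\xi}$, where $\mu_1,\dots,\mu_k$ are distinct and nonzero. Put
$$p(z)=\prod_{i=1}^k(z-\mu_i)^3,\qquad H(f)=\big(p(\partial)f\big)(0).$$
A function $\sum r_ie^{\mu_i\xi}$ with $r_i\in P$ solves the equation $p(\partial)f=0$ of order $3k$. If its truncation vanishes, the function vanishes, and then all $r_i$ vanish. So the tangent spaces are independent.

Since $H(\xi^ae^{\mu\xi})=p^{(a)}(\mu)$, the functional $H$ vanishes on these spaces. In the directions $\xi,\xi^2$ at the first point, its Hessian is
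$$\begin{pmatrix}0&p'''(\mu_1)\\p'''(\mu_1)&p''''(\mu_1)\end{pmatrix}.$$
This is nonsingular, so Corollary 5 applies.

Parametrize each of the other three families by its mean $\mu\ne0$ and variance $2v$. The moments lie in $\mathbb C[\mu^{\pm1},v]$, and their formal generating function is $e^{\mu\xi}(1+v\xi^2+O(v^2))$. At $v=0$ the cone is smooth, with the same tangent spaces as above. Only the lower right entry of the Hessian can change, so the same proof applies.

**Optimality.** Let $d=3k-1$, and write $e^{\xi+z\xi^2}=\sum h_j(z)\xi^j$. Then
$$jh_j=h_{j-1}+2zh_{j-2},\qquad h_j(0)\ne0,\qquad\deg h_j=\lfloor j/2\rfloor.$$
Consecutive $h_j$ are therefore coprime, and the rational function $h_jh_{j+2}/h_{j+1}^2$ has degree $j+1$.

The coefficient of $\xi^j$ in $we^{\mu\xi+z\mu^2\xi^2}$ is $w\mu^jh_j(z)$. Prescribe general values for the coefficients of orders $3i$, $3i+1$ and $3i+2$. There are $3i+1$ choices of $z$, and each determines $w$ and $\mu\ne0$. These solutions are nonsingular by generic smoothness.

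Number the components $i=0,\dots,k-1$. Replace $w_i$ by $\varepsilon^{3i^2+2i}w_i$ and $\mu_i$ by $\varepsilon^{-2i}\mu_i$. Component $i$ enters the $j$th equation with the exponent $3i^2+2i-2ij$, which is uniquely minimized at $i=\lfloor j/3\rfloor$.

After rescaling the equations, the system at $\varepsilon=0$ splits into the $k$ systems just solved. Its $\prod(3i+1)$ nonsingular solutions persist for small $\varepsilon\neq0$, and for an open set of moment vectors. No two differ by a permutation, since the rescaled means increase strictly in modulus with $i$. ∎

## 4. Constructing witnesses

The first tool is a version of the stationarity argument of Ådlandsvik [Å], Nenashev [Ne], and Blomenhofer and Casarotti [BC].

Fix a subspace $F$ of a vector space $W$, and finitely many irreducible families of subspaces of dimension at most $m$. For a vector $\mathbf k$ of nonnegative integers, let $L(\mathbf k)$ be the sum of $k_\tau$ general members of each family $\tau$. Write $\mathbf 1=(1,\dots,1)$.

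The **vertex** for $\mathbf k$ is the set $V$ of vectors that lie in $F+L(\mathbf k+m\mathbf1)$ for a general choice of the members. It is a subspace containing $F$. It is stable under every linear automorphism that preserves $F$ and each family.

**Lemma 6.** The images in $W/V$ of the summands of $L(\mathbf k)$ are independent.

*Proof.* Use bars for images in $W/V$, and suppose the claim fails. For an additional general member $U$ of a suitable family, the function
$$\kappa(\mathbf j)=\dim\big(\bar U\cap\bar L(\mathbf j)\big)$$
then satisfies $\kappa(\mathbf k)\ge1$. It is nondecreasing and at most $m$. Hence $\kappa(\mathbf j-\mathbf1)=\kappa(\mathbf j)\ge1$ for some $\mathbf j=\mathbf k+i\mathbf1$ with $1\le i\le m$.

It follows that deleting any one summand of $L(\mathbf j)$ leaves $\bar U\cap\bar L(\mathbf j)$ unchanged. Replacing the summands one at a time, we see that this nonzero space is independent of their general choice. Its preimage therefore lies in $F+L(\mathbf k+m\mathbf1)$ for a general choice, and so lies in $V$. This is a contradiction. ∎

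We use two consequences.

**(S1)** If $V$ meets a general member of each family only in $0$, then $F$ and the summands of $L(\mathbf k)$ are independent.

**(S2)** Suppose $W$ is irreducible under a group that preserves a family. If $j+m$ general members do not span $W$, then $j$ general members are independent. Indeed, the vertex is $0$.

These statements lose about $m$ points. The next proposition removes the loss. Its proof is related to the differential Horace method [AH] and to Draisma's tropical method [Dr].

Suppose $W=\bigoplus W_i$, with projections $\pi_i$. Suppose $X$ is stable under the maps $\lambda(\tau)$, $\tau\in\mathbb C^*$, that multiply $W_i$ by $\tau^i$. Fix $c$ with $W_c,W_{c+1}\ne0$, and put
$$W^-=\bigoplus_{i\le c}W_i,\qquad W^+=\bigoplus_{i>c}W_i.$$
For general $x\in X$, let $T^\pm(x)$ be the projection of $T_x$ to $W^\pm$, and let
$$C^-(x)=\pi_cT_x,\qquad C^+(x)=\pi_{c+1}T_x.$$
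The vector $\sum_i(i-j)\pi_ix$ lies in $T_x$ and is killed by $\pi_j$. Hence $\dim C^\pm(x)\le m-1$.

Fix a smooth point $x_0$ with $T_{x_0}\subset W^-$. Let $F\subset W^-$ be a subspace containing $T_{x_0}$ and the projections to $W^-$ of all second derivatives of a local parametrization at $x_0$. Let $\rho$ be the largest rank of $\operatorname{Hess}_{H,x_0}$ among the functionals $H$ vanishing on $T_{x_0}+W^+$.

**Proposition 7.** Let $f^\pm\ge0$ and $s^\pm\ge1$ be integers. Let $L^\pm$ be the sum of $f^\pm$ general spaces $T^\pm$ and $s^\pm$ general spaces $C^\pm$. Assume:

1. $\dim(F+L^-)=\dim F+f^-m+s^-(m-1)$;
2. $\dim L^+=f^+m+s^+(m-1)=\dim W^+-s^-$;
3. $L^-+W_c=W^-$ and $L^++W_{c+1}=W^+$.

Put $k=1+f^-+s^-+s^++f^+$. Then $X$ is $k$-nondefective. If $km<N$, a $(k,\rho)$-witness exists.

*Proof.* **The degeneration.** Let $D_\varepsilon$ be the identity on $W^-$, and multiplication by $\varepsilon^{6(i-c)-3}$ on $W_i$ for $i>c$. For general $x$, consider the subspace
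$$D_\varepsilon T_{\lambda(\varepsilon^{-a})x}=D_\varepsilon\lambda(\varepsilon^{-a})T_x.$$
The table lists the exponents of $\varepsilon$, up to a common shift, and the limit of this subspace as $\varepsilon\to0$.

| $a$ | exponents on $W_{c-1},W_c,W_{c+1},W_{c+2}$ | limit | points used |
|---|---|---|---|
| 0 | $0,\ 0,\ 3,\ 9$ | $T^-(x)$ | $f^-$ |
| 2 | $2,\ 0,\ 1,\ 5$ | $C^-(x)\oplus\mathbb C\pi_{c+1}x$ | $s^-$ |
| 4 | $4,\ 0,\ -1,\ 1$ | $C^+(x)\oplus\mathbb C\pi_cx$ | $s^+$ |
| 6 | $6,\ 0,\ -3,\ -3$ | $T^+(x)$ | $f^+$ |

In the second row, the smallest exponent occurs on $W_c$, so the limit contains $C^-(x)$. The tangent vector $\sum(i-c)\pi_ix$ has leading term $\pi_{c+1}x$. The third row is symmetric. By (1) and (2), each listed limit that is used has dimension $m$, so it is the whole limit.

Take $x_0$ together with the points in the table. The sum of their limit spaces is $\Lambda^-\oplus\Lambda^+$, where
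$$\Lambda^-=T_{x_0}+L^-+\langle s^+\text{ vectors }\pi_cx\rangle,\qquad\Lambda^+=L^++\langle s^-\text{ vectors }\pi_{c+1}x\rangle.$$
In each sum, the extra vectors come from points that do not occur in its other terms. They are therefore general relative to those terms.

**The dimension.** Put $r=N-km$. The quotients $W^+/L^+$ and $W^-/(T_{x_0}+L^-)$ have dimensions $s^-$ and $s^++r$. By (3), they are spanned by the irreducible images of $\pi_{c+1}X$ and $\pi_cX$. General vectors from such an image are independent until they span.

Thus $\Lambda^+=W^+$, and $\Lambda^-$ has codimension $\max(r,0)$ in $W^-$. Semicontinuity gives nondefectivity.

**The Hessian.** Let $r>0$. Since $F\cap L^-=0$, every functional on $F/T_{x_0}$ extends to $W^-/(T_{x_0}+L^-)$. So a general functional $H$ on this quotient, extended by zero on $W^+$, has Hessian of rank $\rho$ at $x_0$.

Let $Y$ be the closure of the image of $\pi_cX$ in this quotient. For general $H$, the section $Y\cap\ker H$ spans $\ker H$, so it contains $s^+$ independent vectors. Among independent $s^+$-tuples in $Y$, it is an open condition to be annihilated by some functional of Hessian rank $\rho$. We have just shown that this condition is nonempty. Hence, for general points, some such $H$ vanishes on $\Lambda^-\oplus\Lambda^+$.

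The $k$ limit spaces are independent. So we can choose $H_\varepsilon\to H$ such that $H_\varepsilon\circ D_\varepsilon$ vanishes on the $k$ actual tangent spaces. Since $D_\varepsilon$ tends to the projection onto $W^-$, we also have $H_\varepsilon\circ D_\varepsilon\to H$. For small $\varepsilon\ne0$, the Hessian of $H_\varepsilon\circ D_\varepsilon$ at $x_0$ therefore has rank at least $\rho$. ∎

In the applications it suffices to treat $k=\lceil N/m\rceil-1$ and $k=\lceil N/m\rceil$. The other cases follow by deleting or adding points. So from now on
$$-m<r=N-km\le m.$$

## 5. Proof of Theorem 2

Write $g_i=\pi_ie^Q$, where $Q=\ell+q$.

**Lemma 8.** Let $n\ge2$ and $i\ge4$, and let $\ell,q$ be coprime. The kernel of $\pi_i$ on $Pe^Q$ is spanned by $\sum_j(j-i)g_j$. In particular, $\dim\pi_i(Pe^Q)=m-1$, and $(\pi_i,\pi_j)$ is injective on $Pe^Q$ for $j\ne i$.

*Proof.* We have $jg_j=\ell g_{j-1}+2qg_{j-2}$ and $g_j\equiv\ell^j/j!\pmod q$. So each $g_j$ is nonzero and prime to $q$. By descent to $g_0=1$, consecutive $g_j$ are coprime.

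The stated vector equals $(\ell+2q-i)e^Q$ and lies in the kernel. Modulo this vector, any kernel element has the form $(r_1+r_2)e^Q$ with $r_j\in S_j$. Then $r_1g_{i-1}+r_2g_{i-2}=0$, so $g_{i-1}$ divides $r_2$. As $i-1\ge3$, we get $r_2=r_1=0$. ∎

### Part (a)

Identify $A_d^*$ with the polynomials $\Phi$ of degree at most $d$, acting by $f\mapsto(\Phi(\partial)f)(0)$. Then $\Phi$ annihilates $Pe^\ell$ exactly when it has multiplicity at least three at the point $\ell$.

By Hirschowitz's theorem [Hi], $k$ general triple points impose $\min\big(6k,\binom{d+2}2\big)$ conditions on plane curves of degree $d$, unless $(d,k)$ is $(3,2)$, $(4,2)$ or $(6,5)$. It remains to treat these three cases.

**Case $(3,2)$.** We have $\pi_3(Pe^Q)\supset S_2\ell+S_1q=S_3$. Hence $P+Pe^Q=A_3$.

**Case $(4,2)$.** Lemma 8 gives $P\cap Pe^Q=0$ in $A_4$.

**Case $(6,5)$.** Take four components with covariance zero and means $(\pm1,\pm1)$. The annihilator of their tangent spaces has dimension four, so it consists of the polynomials
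$$\Phi=\sum_{j=0}^3c_j(z_1^2-1)^{3-j}(z_2^2-1)^j.$$
Give the fifth component $e^Q$ mean $(\sqrt2,0)$ and covariance $\operatorname{diag}(0,v)$, with $v$ general. Put $w_j(v)=\mathbb E(Z^2-1)^j$ for $Z\sim N(0,v)$.

If $\Phi$ annihilates $e^Q$, $\xi_1e^Q$ and $\xi_1^2e^Q$, then $\sum c_jw_js^{3-j}=c_0(s-1)^3$. If it also annihilates $\xi_2^2e^Q$, then
$$0=\sum c_jw_j'=c_0\Big(\log\frac{w_2^3}{w_1^3w_3}\Big)'.$$
The fraction is nonconstant, because $w_1(1)=0$ and $w_2(1)=2$. So $c_0=0$, and hence $\Phi=0$. ∎

For fixed $n$ and sufficiently large $d$, the same specialization deduces nondefectivity from the asymptotic theorem of [AH]. Part (b) is uniform in $n$ and also gives identifiability.

### Part (b)

Put $N_i=\dim S_i$ and $a_i=\dim A_i$. Products of elements of $P$ span the polynomials of the corresponding degrees, so
$$a_4\le m^2,\qquad a_6\le m^3,\qquad N\le ma_{d-2}.$$
The hypothesis $N_{d-1}\ge3m^3$ therefore forces $d\ge8$. We apply Proposition 7 with
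$$W^-=A_{d-1},\qquad W^+=S_d,\qquad x_0=1,\qquad F=S_0\oplus\dots\oplus S_4,\qquad f^+=0.$$

**The rank.** Define $H$ on $S_4$ by integration over the real unit sphere, on $S_3$ by summing the coefficients of the $\xi_i^3$, and as zero elsewhere. Its Hessian on $S_1\oplus S_2$ is a real matrix
$$\begin{pmatrix}0&B\\B^{\mathsf T}&G\end{pmatrix},$$
where $G$ is positive definite and $B$ has rank $n$. The Schur complement $-BG^{-1}B^{\mathsf T}$ is negative definite. Thus $\rho=m-1$.

**The integers.** Choose $s^\pm$ with
$$s^+(m-1)+s^-=N_d,\qquad m(m-1)<s^-<m^2.$$
Put $f=f^-=k-1-s^+-s^-$. Then
$$a_{d-1}=fm+s^-(m-1)+m+s^++r.$$
This identity gives three inequalities.

**(i)** $a_4+(f+m)m+(s^-+m)(m-1)<a_{d-1}$.

Indeed, $s^+>(3m^3-m^2)/(m-1)>3m^2$ and $a_4\le m^2$.

**(ii)** $(f-m)m>a_{d-2}$. In particular, $f>m$.

Since $N_d\le nN_{d-1}$ and $m-1\ge5n/2$, we have $s^+\le\frac25N_{d-1}$. Hence
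$$(f-m)m-a_{d-2}\ge\tfrac35N_{d-1}-m^3-2m>0.$$

**(iii)** $(f+s^-)(m-1)>N_{d-1}$.

The left side equals $a_{d-1}-(k-1)+(s^--m-r)$. Now use $k-1<N/m\le a_{d-2}$ and $s^->2m$.

**Hypothesis (2).** We have $(s^++m)(m-1)<N_d$. Apply Lemma 8 and (S2) to the irreducible $\mathrm{GL}_n$-module $S_d$.

**Hypothesis (3).** Suppose $f$ general spaces $Pe^Q$ do not span $A_{d-2}$. Their vertex, for the count $f-m$, is stable under $\mathrm{GL}_n$ and under multiplication by all $e^\ell$. It is therefore an ideal $\bigoplus_{i\ge j}S_i$.

Since $Pe^Q$ maps isomorphically onto $A_2$, failure to span forces $j\ge4$. The vertex then meets $Pe^Q$ only in $0$. By (S1), $(f-m)m\le a_{d-2}$, contrary to (ii). The condition on $W^+$ is trivial.

**Hypothesis (1).** Let $V\subset A_{d-1}$ be the vertex for $F$ and the counts $(f,s^-)$. It is $\mathrm{GL}_n$-stable, so it is a sum of some of the $S_i$. By (i), the general sum $\tilde L=F+L(f+m,s^-+m)$ that contains it is a proper subspace.

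By (3), $V$ omits $S_{d-1}$. Suppose it contains all the other $S_i$. Then $\pi_{d-1}\tilde L\ne S_{d-1}$, and (S2) gives $(f+s^-+m)(m-1)\le N_{d-1}$. This contradicts (iii).

So $V$ omits $S_{d-1}$ and at least one more summand. It therefore meets a general $C^-$, and by Lemma 8 a general $T^-$, only in $0$. Now (S1) gives (1).

Proposition 7 and Corollary 5 complete the proof. ∎

## 6. Proof of Theorem 3

Since $n_j\le m$ and $N\le2^{m-1}$, the hypothesis forces $t\ge4$ and $m\ge21$. Hence also $m\ge2n_1$. Put $\eta=n_1/(2m)$.

For $j\le3$, write $n_j=p_j+q_j$ with $|p_j-q_j|\le1$. Both parts are at least $n_j/3$. For $j\ge4$, put $p_j=n_j$. The *level* of a basis tensor $e_b$, where $b=(b_1,\dots,b_t)$, is the number of indices $j$ with $b_j>p_j$.

We grade $W$ by level and take $c=1$. Reversing the first three index ranges exchanges $W^-$ with $W^+$, and $p_j$ with $q_j$. So the estimates below apply to both halves.

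### 6.1. Numerical estimates

Put
$$\Theta=1+\sum_{j\le3}\frac{q_j}{p_j},\qquad N^-=\dim W^-=\Theta\prod_jp_j,\qquad K=\frac{N^-}m.$$
Level one consists of three boxes, each with at least $N/27$ elements. Thus $K\ge N/(9m)$, and the hypothesis gives
$$\eta^2K>5m^2,\qquad\eta N>1620\,m^3.\tag{6.1}$$
We also claim that
$$M:=\max_{j\le3}p_j\Theta\le m-n_1/2=(1-\eta)m.\tag{6.2}$$
For $\{i,j,l\}=\{1,2,3\}$ we have $p_j\Theta=n_j+p_j(q_i/p_i+q_l/p_l)$. Hence
$$M\le\frac{11n_3}3\qquad\text{and}\qquad M\le2n_3+1+\frac{2(n_3+1)}{n_1-1}.$$
Also $m\ge(t-2)(n_3-1)+2n_1-1$. There are three cases.

- If $t\ge6$, then $m-n_1/2\ge4n_3-2$, which suffices when $n_3\ge6$. When $n_3\le5$, we have $M+n_1/2<21\le m$.
- If $t=5$, the hypothesis gives $n_1^2\ge2000$. So $M\le3n_3\le m-n_1/2$.
- If $t=4$, it gives $n_1^2\ge2000m$. So $M\le2n_3+1+n_1/500\le m-n_1/2$.

Finally, $\prod u_j/(1+\sum(u_j-1))$ is nondecreasing in each $u_j\ge1$. Therefore
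$$\prod_j\frac{u_j}{\nu_j}\le\frac{1+\sum(u_j-1)}{1+\sum(\nu_j-1)}\qquad(1\le u_j\le\nu_j).\tag{6.3}$$

### 6.2. Excluding vertices

**Lemma 9.** Let $f,s\ge0$, and put $D=N^--fm-s(m-1)$. Assume $s\le5m^2$ and $0\le D\le5m^2$. Let $V\subsetneq W^-$ meet a general $T^-$ or a general $C^-$ nontrivially. Then their images in $W^-/V$ satisfy
$$f\dim\bar T^-+s\dim\bar C^->\dim W^-/V.$$

*Proof.* **Reduction to sets.** Consider the product of the triangular groups that send each basis vector $e_i$ into $\langle e_i,e_{i+1},\dots\rangle$. It acts on $W^-=W/W^+$ and preserves the family $T^-$. It acts on $W_1$ through its block diagonal part, so it also preserves the family $C^-$.

Upper bounds on $\dim\bar T^-$ and $\dim\bar C^-$ are closed invariant conditions on $V$ in its Grassmannian. By Borel's fixed point theorem, we may assume that $V$ is stable under this group.

Then $V$ is spanned by the $e_b$ with $b$ outside a nonempty set $B$ of indices of level at most one. The set $B$ is closed under decreasing coordinates. Let $B_1$ be its level-one part. Among the $m-1$ pairs $(j,i)$ with $2\le i\le n_j$, say that $b$ *uses* $(j,i)$ if $b_j=i$. Let $\delta$ and $\gamma$ be the numbers of pairs unused by $B$ and by $B_1$, respectively.

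After a diagonal rescaling, a general tangent space consists of the functions $b\mapsto\sum_j\varphi_j(b_j)$. It is spanned by the constant function and the indicators of the pairs. On $B$, the constant and the indicators of the used pairs are independent: evaluate at the points with at most one coordinate different from $1$.

On $B_1$, the constant is a sum of indicators, and the indicators of the used pairs are again independent. To see this, keep the coordinate with $b_j>p_j$, and lower all the others, or all but one of them, to $1$. Thus
$$\alpha:=\dim\bar T^-=m-\delta,\qquad\dim\bar C^-=m-1-\gamma.$$
We have $\gamma\ge\delta$, so the assumption on $V$ gives $\gamma\ge1$. Put $\omega=N^--|B|$.

**First bound.** One of the three level-one boxes involves at least $\gamma/3$ pairs unused by $B_1$. By (6.3), $B$ omits at least a fraction $\gamma/(3m)$ of that box. This is also true if $B$ misses the box entirely. So
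$$\omega\ge\frac{N\gamma}{81m}.\tag{6.4}$$

**Second bound.** Put
$$u_j=\max_{b\in B}b_j,\qquad a_j=\min(u_j,p_j),\qquad h_j=u_j-a_j,\qquad q=q_1+q_2+q_3,$$
$$y=\frac{1+\sum(a_j-1)}{m-q}\in(0,1],\qquad z=\sum_{j\le3}(q_j-h_j)\in[0,q].$$
Then $q\ge n_1=2\eta m$ and $\alpha=y(m-q)+q-z$. Count the indices of level at most one in the box with sides $u_j$, noting that $h_j>0$ forces $a_j=p_j$. By (6.2) and (6.3),
$$\frac{|B|}{N^-}\le\Big(\prod_j\frac{a_j}{p_j}\Big)\frac{1+\sum_{j\le3}h_j/p_j}{\Theta}\le y\Big(1-\frac{(1+\eta)z}m\Big).$$
Rearranging gives
$$\alpha-|B|/K\ge(1-y)(q-z)+\eta yz.\tag{6.5}$$
Note also that $K-5m^2\le f\le K$.

**Case $z\ge q/2$.** Here $z\ge\eta m$. Since $\alpha\le ym+(1-y)(q-z)$, the right side of (6.5) is at least $\eta^2\alpha$. By (6.1),
$$|B|\le(1-\eta^2)K\alpha<f\alpha.$$

**Case $z\le q/2$.** Here $q-z\ge\eta m$. Since $\delta\le(1-y)m+yz$, the right side of (6.5) is at least $\eta\delta$. Thus $\omega\ge(1+\eta)K\delta$, and so $f\delta\le(1-\eta/2)\omega$. By (6.4) and (6.1),
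$$D+s\gamma\le10m^2\gamma\le810m^3\omega/N<\eta\omega/2.$$
Therefore
$$f\alpha+s(m-1-\gamma)=N^--D-f\delta-s\gamma>N^--\omega=|B|.\qquad∎$$

### 6.3. Nondefectivity

Take $q_j=\lfloor n_j/2\rfloor$ for $j\le3$, and $x_0=e_{(1,\dots,1)}$. Let $F$ be spanned by those $e_b\in W^-$ with at most two coordinates different from $1$. Then $\dim F\le m^2$.

Put $s^+=3m^2$. Choose integers $s^-\in[3m^2,3m^2+m)$ and $f^+$ with
$$f^+m+s^+(m-1)+s^-=\dim W^+.$$
Put $f^-=k-1-f^+-s^+-s^-$. The quantity $D$ of Lemma 9 equals $s^-$ in the upper half, and $s^++m+r$ in the lower half. Both values lie in $[3m^2,4m^2]$. By (6.1), $f^\pm\ge m$.

Consider the lower half. We have
$$\dim F+(f^-+m)m+(s^-+m)(m-1)<N^-,$$
so the vertex is a proper subspace. By Lemmas 6 and 9, it meets a general $T^-$ and a general $C^-$ only in $0$. Now (S1) gives hypothesis (1) of Proposition 7.

Next apply Lemma 9 with $f=f^--m$, $s=s^-$ and $V=W_1$. It shows that $f^--m$ general spaces $\pi_0T_x$ are dependent. The space $W_0$ is irreducible under $\prod\mathrm{GL}_{p_j}$. By (S2), $f^-$ such spaces span $W_0$. Hence $L^-+W_1=W^-$.

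The same arguments in the upper half, with $F=0$, give (2) and the rest of (3). So Proposition 7 applies, and $X$ is nondefective.

### 6.4. Identifiability

Index the rows and columns of the Hessian on $T_{x_0}/\mathbb Cx_0$ by the pairs $(j,i)$ with $i\ge2$. Call a pair *high* if $i>p_j$. For $H$ vanishing on $T_{x_0}+W^+$, an entry is forced to be zero exactly when its two pairs belong to the same factor or are both high. The other entries are arbitrary, subject to symmetry. Put $e=m-n_t$.

**Suppose $n_t-1\le e$.** We show that $\rho=m-1$. Let $I\times J$ be a nonempty block of forced zeros.

- If both $I$ and $J$ contain a pair that is not high, they lie in one factor. So $|I|+|J|\le2(n_t-1)\le m-1$.
- If only one of them does, say $I$, then $J$ consists of high pairs of one factor. So $|J|\le n_t-1$, and $I$ avoids the last factor. Again $|I|+|J|\le m-1$.
- If neither does, then $|I|+|J|\le n_1+n_2+n_3\le m-1$, since $\sum_{j\ge4}(n_j-1)\ge(m-1)/4\ge3$.

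By the Frobenius–König theorem, some permutation avoids all forced zeros. In a generic symmetric determinant, permutations that give the same monomial differ by reversing cycles, so they have the same sign. The determinant is therefore nonzero, and Corollary 5 applies.

**Suppose $n_t-1>e$.** The block pairing the last factor with the others is arbitrary. Choosing it of rank $e$ gives $\rho\ge2e$.

At a point $x=w\otimes v$ with $v\in\mathbb C^{n_t}$, the subspace $U=w\otimes\mathbb C^{n_t}$ lies in $X$. It is therefore isotropic for every Hessian, and it has codimension $e$ in $T_x$. If a Hessian has rank at least $2e$, its pairing of $U$ with $T_x/U$ has rank $e$. Its radical is then contained in $U$.

Let $\sum w_i\otimes v_i=\sum w_i'\otimes v_i'$ be two decompositions of a general point of $\sigma_k$, where $km<N$. Contract the equality of Proposition 4 with all functionals on the last factor. This gives
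$$\langle w_1,\dots,w_k\rangle=\langle w_1',\dots,w_k'\rangle.$$
The Segre variety of the first $t-1$ factors has codimension $N/n_t-(e+1)$. This is at least $k$, because $N/n_t-N/m\ge N/m^2\ge m$. By the trisecant lemma, the $w_i'$ agree with the $w_i$ up to order and scalars. The $w_i$ are independent, so the two decompositions coincide. ∎
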